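# Fourier's law and Couette flow with arbitrary wall data for the Boltzmann equation for non-cutoff Maxwell molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady Boltzmann equation for Maxwell molecules between two diffusely reflecting plates. The temperatures and tangential velocities of the plates are arbitrary, and the collision kernel may have a non-integrable angular singularity. We construct weak solutions for every Knudsen number $\varepsilon$. We then show that, as $\varepsilon\to0$, all weak solutions converge to the local Maxwellian given by the compressible Navier–Stokes–Fourier equations with no-slip boundary conditions. The hydrodynamic fields and the rescaled fluxes converge at rate $\sqrt\varepsilon$. This gives the nonlinear laws of Fourier and Newton without any smallness assumption. Earlier derivations concerned particular solutions, small data and kernels with angular cutoff. The proof combines exact moment equations, an anisotropic Povzner inequality and a comparison principle in Fourier space.

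**Mathematical Subject Classification:** 35Q20, 82C40, 76P05

## 1 Introduction

A steady dilute gas of unit mass between plates at $x=0$ and $x=1$ is described by

$$\varepsilon\,v_1\partial_xF=Q(F,F),\qquad \int_0^1\!\!\int_{\mathbb R^3}F\,dv\,dx=1. \tag{1.1}$$

Here $F=F(x,v)\ge0$, and $\varepsilon>0$ is the Knudsen number. The collision operator is

$$Q(F,F)=\int_{\mathbb R^3}\int_{S^2}B\,(F'F_*'-FF_*)\,d\sigma\,dv_*,\qquad v',\,v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,$$

with the usual abbreviations $F'=F(x,v')$, and so on. We consider Maxwell molecules, for which $B=b(\cos\theta)$ depends only on the angle $\theta$ between $v-v_*$ and $\sigma$. The physical example is the repulsive potential $1/r^4$, where $\sin\theta\,b(\cos\theta)\sim\theta^{-3/2}$ as $\theta\to0$.

The left and right plates have temperatures $T_-,T_+>0$ and velocities $U_-,U_+\in\{0\}\times\mathbb R^2$. Diffuse reflection means that the traces $F_-=F(0,\cdot)$ and $F_+=F(1,\cdot)$ satisfy

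$$F_\pm=a_\pm M_\pm\ \text{ for }\pm v_1<0,\qquad a_\pm=\int_{\pm v_1>0}|v_1|F_\pm\,dv,\qquad M_\pm=\frac{e^{-|v-U_\pm|^2/2T_\pm}}{2\pi T_\pm^2}. \tag{1.2}$$

For small $\varepsilon$, one expects $F$ to be close to a local Maxwellian whose density, tangential velocity and temperature solve

$$(\bar\rho\bar T)'=0,\qquad\big(\mu(\bar T)\bar U'\big)'=0,\qquad\big(\kappa(\bar T)\bar T'+\mu(\bar T)\bar U\cdot\bar U'\big)'=0, \tag{1.3}$$

with $\int_0^1\bar\rho\,dx=1$ and $(\bar U,\bar T)=(U_\pm,T_\pm)$ at the plates. We prove this for arbitrary $U_\pm$ and $T_\pm$.

### 1.1 Steady flows in a slab and existing results

The derivation of Fourier's law in a stationary non-equilibrium state is a classical problem of statistical mechanics [9]. For its kinetic version, see the survey [20].

Esposito, Lebowitz and Marra [18, 19] constructed solutions in a slab that converge to the compressible Navier–Stokes solution. They require the temperature gap and the relative velocity of the plates to be small. Slip corrections were justified in [14], and general domains were studied in [15, 16, 17]. Couette flow at fixed Knudsen number was treated in [13] for cutoff Maxwell molecules, and recently in [10] for non-isothermal plates. These works are perturbative and assume an angular cutoff.

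For large data and cutoff kernels, Arkeryd and Nouri [4] proved existence at fixed Knudsen number. Measure solutions with a truncation at small velocities had been obtained in [3]. These compactness results do not describe the limit $\varepsilon\to0$.

For Maxwell molecules, collision moments can be computed exactly [23]. The moment hierarchy has special solutions describing heat conduction and Couette flow, see [5, 22]. These concern the bulk of the gas and do not solve the boundary value problem.

To our knowledge, the hydrodynamic limit of (1.1)–(1.2) for large data was open for every collision kernel, and the existence of solutions for large data was open without cutoff.

Our starting point is the method used by Kepka [25] for homoenergetic flows of non-cutoff Maxwell molecules, which builds on [8, 24]. There, closed equations for low moments determine the macroscopic part of the solution. The rest is controlled by homogeneous functions of degree $q>2$, which collisions strictly decrease. These are $|v|^q$ in the Povzner inequality and $|k|^q$ in a comparison principle for the Fourier transform. Steady states come from Schauder's theorem, and the estimates survive the removal of the cutoff.

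In a slab there is a new obstacle. The Povzner inequality (see e.g. [27]) needs a pointwise bound on the energy per particle. The moment equations give pointwise bounds only on moments containing a factor $v_1^2$, and these do not see particles moving parallel to the plates. We therefore replace $|v|^q$ by an anisotropic homogeneous function whose Povzner error term contains this factor.

### 1.2 Overview and main results

**Notation.** We set

$$u=v-v_*,\quad m=\tfrac12(v+v_*),\quad S=(|v|^2+|v_*|^2)^{1/2},\quad Y=u\otimes u-\tfrac13|u|^2I.$$

A function of $(m,|u|)$, such as $S$, is unchanged by collisions. We call such a function *invariant*. We write $\langle\psi,g\rangle=\int\psi g\,dv$ and $v_\parallel=(0,v_2,v_3)$.

The Maxwellian of unit mass, mean $U$ and temperature $T$ is $\mathcal M_{U,T}$. The density, mean velocity and temperature of $F(x,\cdot)$ are $\rho_F,U_F,T_F$.

A *test function* is a function $\psi\in C^2(\mathbb R^3)$ whose second derivatives grow at most polynomially. We put

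$$[\psi]=\psi'+\psi_*'-\psi-\psi_*,\qquad \mathcal A\psi(v,v_*)=\int_{S^2}b(\cos\theta)\,[\psi]\,d\sigma,$$

where the azimuthal integration is done first.

**Assumption on the kernel.** The function $b:[-1,1)\to[0,\infty)$ is continuous and not identically zero. Either

$$\theta^{1+2s}\sin\theta\,b(\cos\theta)\to K_b>0\quad(\theta\to0)\qquad\text{for some }s\in(0,1), \tag{1.4}$$

or $b$ is integrable on $S^2$ (the cutoff case). In both cases $\Lambda=\int b\,\theta^2d\sigma<\infty$. We define

$$\nu=\frac34\int_{S^2}b\sin^2\theta\,d\sigma,\qquad\mu(T)=\frac T\nu,\qquad\kappa(T)=\frac{15\,T}{4\nu}. \tag{1.5}$$

**Main result.** In the variable $z=\int_0^x\bar\rho$, system (1.3) says that $\bar U$ and $\frac{15}4\bar T+\frac12|\bar U|^2$ are affine. Its unique solution is therefore given in this variable by

$$\tilde U(z)=(1-z)U_-+zU_+,\qquad\tilde T(z)=(1-z)T_-+zT_++\tfrac2{15}|U_+-U_-|^2z(1-z). \tag{1.6}$$

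The pressure is $\bar P=\bar\rho\bar T=\int_0^1\tilde T\,dz$, and the position is $\bar x(z)=\bar P^{-1}\int_0^z\tilde T$.

**Definition 1.1.** A *weak solution* consists of a nonnegative $F\in L^1((0,1)\times\mathbb R^3)$ of mass one and nonnegative functions $F_\pm$ satisfying (1.2), with the following properties.

(a) For every $q\ge0$, the integrals $\iint|v|^qF$, $\iiint|u|^2S^qFF_*$ and $\int|v_1||v|^qF_\pm$ are finite.

(b) For every test function $\psi$, the map $x\mapsto\langle v_1\psi,F\rangle$ has an absolutely continuous representative with end values $\langle v_1\psi,F_\pm\rangle$, and

$$\varepsilon\frac d{dx}\langle v_1\psi,F\rangle=\frac12\iint\mathcal A\psi\,FF_*\,dv\,dv_*. \tag{1.7}$$

(c) The entropy inequality holds:

$$I_-+I_++\frac1\varepsilon\int_0^1D(F)\,dx\le\frac{\langle v_1|v-U_+|^2,F_+\rangle}{2T_+}-\frac{\langle v_1|v-U_-|^2,F_-\rangle}{2T_-}, \tag{1.8}$$

where

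$$D(F)=\frac14\iiint b\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*},\qquad I_\pm=\int_{\pm v_1>0}|v_1|F_\pm\log\frac{F_\pm}{a_\pm M_\pm}\,dv\ge0.$$

For classical solutions, (1.8) is the usual entropy balance, with the boundary terms of Darrozès and Guiraud [11]. Condition (a) is only qualitative: no bound uniform in $\varepsilon$ is assumed. By (1.7), the fluxes

$$P_F=\langle v_1^2,F\rangle,\qquad\tau_F=\langle v_1v_\parallel,F\rangle,\qquad e_F=\tfrac12\langle v_1|v|^2,F\rangle$$

do not depend on $x$.

**Definition 1.2** ([21]). For probability measures $g,h$ with Fourier transforms $\hat g,\hat h$, let $d_2(g,h)=\sup_{k\neq0}|\hat g(k)-\hat h(k)|/|k|^2$.

**Theorem 1.3.** *Let $T_\pm>0$ and $U_\pm\in\{0\}\times\mathbb R^2$ be arbitrary. There is a constant $C=C(b,U_\pm,T_\pm)$ such that the following holds.*

*(i) For every $\varepsilon>0$, problem (1.1)–(1.2) has a weak solution.*

*(ii) For $\varepsilon\in(0,1]$, every weak solution satisfies*

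$$|P_F-\bar P|+\Big|\frac{\tau_F}\varepsilon+\mu(\bar T)\bar U'\Big|+\Big|\frac{e_F}\varepsilon+\kappa(\bar T)\bar T'+\mu(\bar T)\bar U\cdot\bar U'\Big|\le C\sqrt\varepsilon, \tag{1.9}$$

$$\int_0^1\Big(|\rho_F-\bar\rho|+\rho_F|U_F-\bar U|+\rho_F|T_F-\bar T|\Big)dx\le C\sqrt\varepsilon. \tag{1.10}$$

*(iii) For $\varepsilon\in(0,1]$, every weak solution satisfies*

$$\int_0^1\rho_F\,d_2\big(F/\rho_F,\mathcal M_{U_F,T_F}\big)\,dx\le C\varepsilon\log(2/\varepsilon). \tag{1.11}$$

*Moreover, for every family $(F^\varepsilon)$ of weak solutions and every $q\ge0$,*

$$\lim_{\varepsilon\to0}\int_0^1\!\!\int_{\mathbb R^3}(1+|v|)^q\,\big|F^\varepsilon-\bar\rho\,\mathcal M_{\bar U,\bar T}\big|\,dv\,dx=0.$$

**Remark 1.4.** We do not prove uniqueness at fixed $\varepsilon$, and the theorem does not need it. Formal expansions suggest that the optimal rate in (ii) is $\varepsilon$. The restriction to Maxwell molecules is essential for our proof.

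Section 2 contains the Povzner inequality and the proof of (i). Parts (ii) and (iii) are proved in Section 3. In Section 4 we specialize the result to heat conduction and to shear.

## 2 Solvability of the boundary value problem

We first collect estimates that serve both for existence and for the limit $\varepsilon\to0$. Constants may depend on $b,U_\pm,T_\pm$ and on the order $q$ of a moment. They depend on $\varepsilon$ only in Subsection 2.4.

### 2.1 The equation in the mass variable

**Lemma 2.1.** *Let $\psi\in C^2$ and $\|\psi\|_S=\max_{|w|\le S}|D^2\psi(w)|$. Then*

$$|[\psi]|\le C|u|^2\|\psi\|_S,\qquad|\mathcal A\psi|\le C\Lambda|u|^2\|\psi\|_S, \tag{2.1}$$

*with an absolute constant $C$. The function $r^{-2}\mathcal A\psi(m+r\omega,m-r\omega)$ extends continuously to $(m,r,\omega)\in\mathbb R^3\times[0,\infty)\times S^2$. Its value at $r=0$ is $-2\nu D^2\psi(m):(\omega\otimes\omega-I/3)$. If $\psi$ is a polynomial of degree at most three, then*

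$$\mathcal A\psi=-\tfrac\nu2\,D^2\psi(m):Y. \tag{2.2}$$

*Proof.* Let $H_{m,r}(\sigma)=r^{-2}\big(\psi(m+r\sigma)+\psi(m-r\sigma)-2\psi(m)\big)$ for $r>0$, and $H_{m,0}(\sigma)=D^2\psi(m):\sigma\otimes\sigma$. The map $(m,r)\mapsto H_{m,r}\in C^2(S^2)$ is continuous. For $r=|u|/2$ its norm is at most $C\|\psi\|_S$, since $|m|+r\le S$.

With $\omega=u/|u|$, we have $[\psi]=r^2(H_{m,r}(\sigma)-H_{m,r}(\omega))$. By Taylor's formula and azimuthal averaging, the operator $H\mapsto\int b(\omega\cdot\sigma)(H(\sigma)-H(\omega))\,d\sigma$ maps $C^2(S^2)$ to $C(S^2)$ with norm at most $C\Lambda$. Also,

$$\int b(\omega\cdot\sigma)(\sigma\otimes\sigma-\omega\otimes\omega)\,d\sigma=-2\nu(\omega\otimes\omega-I/3).$$

Finally, $H_{m,r}=H_{m,0}$ for polynomials of degree at most three. ∎

Let $F$ be a weak solution. Since $P_F>0$, we have $\rho_F>0$ almost everywhere. Hence $z=\int_0^x\rho_F$ is an absolutely continuous bijection of $[0,1]$ with absolutely continuous inverse. This classical change of variables is also used in [4].

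Put $f(z,v)=F(x,v)/P_F$. Let $\rho,U,T$ be the density, mean velocity and temperature of $f$, and write

$$\langle\!\langle\Phi\rangle\!\rangle=\frac1{2\rho}\iint\Phi\,ff_*\,dv\,dv_*.$$

From now on, $a_\pm$ and $I_\pm$ refer to $f$. Condition (1.2) is unchanged, and we have

$$\varepsilon\frac d{dz}\langle v_1\psi,f\rangle=\langle\!\langle\mathcal A\psi\rangle\!\rangle, \tag{2.3}$$

$$\langle v_1,f\rangle=0,\qquad\langle v_1^2,f\rangle=1,\qquad\langle v_1v_\parallel,f\rangle=\tau,\qquad\langle v_1|v|^2,f\rangle=2e, \tag{2.4}$$

$$I_-+I_++\frac1\varepsilon\int_0^1\frac{D(f)}\rho\,dz\le\frac{e-U_+\cdot\tau}{T_+}-\frac{e-U_-\cdot\tau}{T_-}, \tag{2.5}$$

where $(\tau,e)=(\tau_F,e_F)/P_F$. Conversely, one recovers $F$ from $f$ through

$$P_F=\int_0^1\frac{dz}\rho,\qquad\frac{dx}{dz}=\frac1{P_F\,\rho}. \tag{2.6}$$

We use the moments

$$\mathcal D_q=\langle\!\langle|u|^2S^{q-2}\rangle\!\rangle,\quad N_q=\frac{\langle|v|^q,f\rangle}\rho,\quad W_q=\langle v_1^2|v|^q,f\rangle,\quad O_q=\sum_\pm\langle|v_1||v|^q,f_\pm\rangle,$$

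and abbreviate $W=W_2$.

**Lemma 2.2.** *We have*

$$c\le a_\pm\le C,\qquad O_0+O_2\le C,\qquad1/\rho\le W. \tag{2.7}$$

*For $q\ge2$ and $K\ge8$,*

$$N_q\le(8W)^{q/2}+32W\mathcal D_q,\qquad N_{q-2}\le(KW)^{(q-2)/2}+32K^{-1}\mathcal D_q. \tag{2.8}$$

*Proof.* Since $\langle v_1^2,f_\pm\rangle=1$, condition (1.2) gives $a_\pm\le C$, and hence $O_0\le C$. The energy flux is constant, so the two plates together absorb as much energy as they emit. Thus $O_2\le C$. The Cauchy–Schwarz inequality gives $1\le2a_\pm O_2$ and $1\le\rho W$.

The probability measure $v_1^2f\,dv$ gives mass at least $1/2$ to $\{|v|^2\le2W\}$. This set therefore has $f$-mass at least $1/(4W)$. If $v_*$ lies in it and $|v|^2\ge8W$, then $|u|\ge|v|/2$. Hence

$$\frac1\rho\int_{|v|^2\ge8W}|v|^qf\,dv\le32W\mathcal D_q,$$

which implies both inequalities in (2.8). ∎

### 2.2 An anisotropic Povzner inequality

**Lemma 2.3.** *For every $q\ge3$ there is $\psi_q\in C^2(\mathbb R^3)$, homogeneous of degree $q$, such that $c|v|^q\le\psi_q\le|v|^q$ and*

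$$\mathcal A\psi_q\le-c\,|u|^2S^{q-2}+C\big(v_1^2|v_*|^{q-2}+v_{*1}^2|v|^{q-2}\big). \tag{2.9}$$

*Proof. Step 1.* We claim that two properties suffice.

(A) $\mathcal A\psi_q(\omega,0)<0$ for all $\omega\in S^2$.

(B) $r^{-2}\mathcal A\psi_q(m+r\omega,m-r\omega)<0$ on the compact set $\{m_1=\omega_1=0,\ r\ge0,\ |m|^2+r^2=1/2\}$.

Let $R$ be the bracket in (2.9). If (2.9) fails for all constants, homogeneity gives a sequence of pairs with $S=1$, $u\ne0$ and

$$|u|^{-2}\mathcal A\psi_q>-1/j+j|u|^{-2}R.$$

By (2.1), $|u|^{-2}R\to0$. Take a limit point in the variables $(m,r,\omega)$. At this point $r^{-2}\mathcal A\psi_q\ge0$. If $v=0$ or $v_*=0$ there, this contradicts (A), since $\mathcal A\psi_q$ is symmetric. Otherwise $(v_1^2+v_{*1}^2)/|u|^2\to0$. Then $m_1=\omega_1=0$ at the limit point, contradicting (B).

We take $\psi_q=|v|^q-\phi_\delta$, where $\phi_\delta=|v|^qh_\delta(v_1/|v|)$, $\delta\in(0,1]$, and

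$$h_\delta(t)=\alpha\big((\delta^2+t^2)^s-\delta^{2s}\big)\ \text{ under (1.4)},\qquad h_\delta(t)=\frac{(1-2^{-q})\,t^2}{\delta^2+t^2}\ \text{ in the cutoff case}.$$

Here $\alpha\in(0,1/2]$ will be fixed below. In both cases $h_\delta(0)=h_\delta'(0)=0$. As $\delta\downarrow0$, the function $h_\delta$ increases and $h_\delta''(0)\to\infty$.

*Step 2: property (A).* As in [25], the function $|v|^q$ satisfies

$$\mathcal A|\cdot|^q(\omega,0)=-\lambda(q),\qquad\lambda(q)=\int b\,\big(1-\cos^q\tfrac\theta2-\sin^q\tfrac\theta2\big)\,d\sigma>0.$$

Assume (1.4), and let $d=\max(\delta,|\omega_1|)$. We bound $\mathcal A\phi_\delta(\omega,0)$ from below, dropping the term $\phi_\delta(v_*')\ge0$.

For $\theta\le d/2$, the point $v'$ lies in the ball of radius $d/4$ about $\omega$. On this ball $|\nabla\phi_\delta|+|D^2\phi_\delta|\le C\alpha d^{2s-2}$. The azimuthal average of $v'-\omega$ is $O(\theta^2)$. These angles therefore contribute at least

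$$-C\alpha d^{2s-2}\int_0^d\theta^{1-2s}d\theta\ge-C\alpha.$$

The angles $\theta>d/2$ contribute at least $-C\phi_\delta(\omega)d^{-2s}\ge-C\alpha$, because $h_\delta(t)\le\alpha|t|^{2s}$. The constants do not depend on $\delta$. Fixing $\alpha$ small gives (A) for every $\delta$.

In the cutoff case, $\psi_q=2^{-q}|v|^q+\chi_\delta$, where $\chi_\delta\ge0$ decreases to zero off the plane $\{v_1=0\}$. Hence

$$\mathcal A\psi_q(\omega,0)\le-2^{-q}\lambda(q)+\int b\,\big(\chi_\delta(v')+\chi_\delta(v_*')\big)\,d\sigma.$$

By Dini's theorem the integral tends to zero uniformly in $\omega$. So (A) holds for small $\delta$.

*Step 3: property (B).* On the set in (B) we have $\phi_\delta(v)=\phi_\delta(v_*)=0$. The continuous functions $r^{-2}\mathcal A\psi_q$ therefore decrease as $\delta\downarrow0$. By compactness, it suffices to show that their limit is negative at each point.

If $r=0$, then $D^2\phi_\delta(m)=h_\delta''(0)|m|^{q-2}e_1\otimes e_1$. By Lemma 2.1 the limit is $-\infty$.

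If $r>0$ and (1.4) holds, monotone convergence gives

$$\mathcal A\phi_\delta\to\alpha\int b\,\big(|v'|^{q-2s}+|v_*'|^{q-2s}\big)|r\sigma_1|^{2s}\,d\sigma=+\infty.$$

Indeed, the bracket is bounded below and $\sigma_1=\sin\theta\cos\varphi$ for a suitable azimuth $\varphi$. The integral thus diverges like $\int_0\theta^{-1}d\theta$.

If $r>0$ in the cutoff case, the limit of $\mathcal A\psi_q$ is

$$\int b\,\Big(2^{-q}\big(|v'|^q+|v_*'|^q\big)-|v|^q-|v_*|^q\Big)d\sigma\le\big(2^{-q}-2^{1-q/2}\big)\int b\,d\sigma<0.\qquad∎$$

### 2.3 Consequences of finite entropy dissipation

Let $b_\circ$ be $\min(b,1)$, normalized to have integral one on $S^2$.

**Lemma 2.4.** *Let $g\ge0$ be integrable and let $\Theta$ be invariant. Then, whenever the right-hand sides are finite,*

$$\iiint b_\circ|\Theta|\,|g'g_*'-gg_*|\le CD(g)^{1/2}\Big(\iint\Theta^2gg_*\Big)^{1/2}, \tag{2.10}$$

$$\Big|\iint\Theta\,Y\,gg_*\Big|\le CD(g)^{1/2}\Big(\iint\Theta^2|u|^4gg_*\Big)^{1/2}. \tag{2.11}$$

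*Proof.* For (2.10), use $|a-a'|=|\sqrt a-\sqrt{a'}|(\sqrt a+\sqrt{a'})$, the inequality $4(\sqrt a-\sqrt{a'})^2\le(a-a')\log(a/a')$, and Cauchy–Schwarz.

As in Lemma 2.1, $\int b_\circ(Y'-Y)\,d\sigma=-c_\circ Y$ with $c_\circ>0$. Therefore $c_\circ\iint\Theta Ygg_*=\iiint b_\circ\Theta Y(gg_*-g'g_*')$, and (2.10) applies. ∎

We also need $D$ for measures. Write $\xi=(v,v_*)$ and $\xi'=(v',v_*')$. For a nonnegative Radon measure $\Gamma$ on $\{\xi\ne\xi'\}$, let $\Gamma^*$ be its image under $\xi\leftrightarrow\xi'$. Let $\gamma,\gamma^*$ be the densities of $\Gamma,\Gamma^*$ with respect to $\Gamma+\Gamma^*$, and set

$$\mathcal J(\Gamma)=\frac14\int(\gamma-\gamma^*)\log\frac\gamma{\gamma^*}\,d(\Gamma+\Gamma^*).$$

The integrand is nonnegative, convex, lower semicontinuous and homogeneous of degree one. By Reshetnyak's theorem [2, Thm. 2.38], $\mathcal J$ is lower semicontinuous under vague convergence. If $\mathcal J(\Gamma)<\infty$, then $\Gamma$ and $\Gamma^*$ have the same null sets.

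For a finite measure $g$, we set $D(g)=\mathcal J(\Gamma)$. Here $\Gamma$ is the *collision measure*, that is, the image of $b\,d\sigma\,g(dv)g(dv_*)$ under $(\xi,\sigma)\mapsto(\xi,\xi')$. This agrees with the previous definition when $g$ is a function.

The next lemma uses the smoothing effect of the iterated gain term, an idea from [1, 26].

**Lemma 2.5.** *(i) A probability measure $g$ with $D(g)<\infty$ is either a Dirac mass or absolutely continuous.*

*(ii) If probability densities $g_j$ converge weakly to a Maxwellian $\mathcal M$ and $D(g_j)\to0$, then $g_j\to\mathcal M$ in $L^1$.*

*Proof.* Let $Q^+(g,h)$ be the law of $v'$ when $(v,v_*,\sigma)$ has law $b_\circ\,d\sigma\,g(dv)h(dv_*)$. Put

$$R(g)=Q^+(Q^+(g,g),g)=\int p(v,v_*,w)\,dg^{\otimes3}.$$

The probability measure $p(v,v_*,w)$ is the image of a bounded density on $S^2\times S^2$ under the map

$$(\sigma,\tilde\sigma)\mapsto\tfrac12(v'+w)+\tfrac12|v'-w|\,\tilde\sigma.$$

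Let $v\ne v_*$. This map has rank three unless $v'=w$ or $\tilde\sigma+(v'-w)/|v'-w|$ is parallel to $\sigma$. These exceptions form a closed null set. Remove a neighborhood of it of small measure, and apply the implicit function theorem on the remainder. This shows that $p$ has a density which depends continuously in $L^1$ on $(v,v_*,w)$, for $v\ne v_*$.

(i) Finite dissipation implies that $g\otimes g$ is absolutely continuous with respect to the law of $(v',v_*')$. This law gives no mass to sets $\{a\}\times(\mathbb R^3\setminus\{a\})$. So if $g$ is not a Dirac mass, it has no atoms. Then $g\ll Q^+(g,g)\ll R(g)\ll dv$.

(ii) By (2.10), $\|g_j-R(g_j)\|_{L^1}\le2\|g_j-Q^+(g_j,g_j)\|_{L^1}\to0$. The continuity of $p$ and Skorokhod's representation give $R(g_j)\to R(\mathcal M)=\mathcal M$ in $L^1$. ∎

### 2.4 Existence of weak solutions

*Proof of Theorem 1.3 (i).* Fix $\varepsilon>0$. We truncate small normal velocities as in [3]. Concentration is then excluded by the entropy dissipation, as in [4, 12].

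*Step 1: a truncated problem.* Let $b_n=\min(b,n)$ and $\mathcal V=\{|v_1|\ge n^{-3},\ |v|\le3n\}$. Choose a continuous invariant function $\zeta_n$ with values in $[0,1]$ such that

- $\zeta_n=1$ if $|u|\ge2/n$ and $S\le n$;
- $\zeta_n=0$ if $|u|\le1/n$ or $S\ge2n$.

Put $B_n=\zeta_nb_n\mathbf 1\{v,v_*,v',v_*'\in\mathcal V\}$. Let $M_\pm^n$ be $M_\pm\mathbf 1_{\mathcal V}$, normalized to have unit flux through each half-space.

We claim that there are measures $f^n_z$ on $\mathcal V$, Lipschitz in $z$ for the total variation norm, which satisfy (1.2) and (2.3)–(2.5) with $B_n,M^n_\pm$ in place of $b,M_\pm$. For measures, $I_\pm$ denotes the relative entropy of the outgoing flux.

The operator $Kh(\xi)=\zeta_n\int b_nh(\xi')\,d\sigma$ is symmetric on $L^2(\mathbb R^6)$. Let $\Pi_\eta$ be convolution with a smooth radial mollifier of radius $\eta$. Then $\Pi_\eta K\Pi_\eta$ has a smooth symmetric kernel $k_\eta\ge0$ with $\int k_\eta(\xi,\xi')\,d\xi'\le4\pi n$. This kernel is unchanged when the two particles are exchanged in both $\xi$ and $\xi'$. For $0\le f\in C([0,1]\times\mathcal V)$, set

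$$G[f]=\frac1{\rho+\eta}\int_{\mathcal V^3}k_\eta\,f'f_*'\,dv_*\,d\xi',\qquad\ell[f]=\frac1{\rho+\eta}\int_{\mathcal V^3}k_\eta\,f_*\,dv_*\,d\xi'.$$

Let $a[f]=a_-[f]+a_+[f]$ be the total outgoing mass flux. Given $f$ with $a[f]=1$, solve

$$\varepsilon v_1\partial_zH+\ell[f]H=G[f]$$

with incoming data $a_\pm[f]M^n_\pm$. Put $\mathcal Tf=H/a[H]$.

Let $A=1+\varepsilon^{-1}\iint G[f]$. Duhamel's formula gives $\langle|v_1|,H\rangle\le A$ and $a[H]\ge e^{-4\pi n^4/\varepsilon}A$. Hence, for a large constant $C_n$ independent of $\eta$, the map $\mathcal T$ preserves the nonempty closed convex set

$$\mathscr U=\{f\ge0:\ a[f]=1,\ \sup_z\rho\le C_n\}.$$

On $\mathscr U$, the functions $G[f]$ and $\ell[f]$ are uniformly bounded and uniformly Lipschitz in $v$. So $\mathcal T$ is continuous, with bounded and equicontinuous image. Schauder's theorem gives a fixed point, that is, $H=a[H]f$. Integrating the equation for $H$ and using $\iint G[f]=\iint\ell[f]f$, we find

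$$(a[H]-1)\Big(\varepsilon+\iint\ell[f]f\Big)=0.$$

Thus $H=f$.

Since $\|\partial_zf\|_{L^1_v}\le C_n\rho$, Gronwall's lemma gives $\rho\ge c_n>0$, uniformly in $\eta$. In particular $a_\pm>0$ and $f>0$. Multiplication by $\log f$ gives the entropy balance (1.8) as an identity. Its bulk term is $\varepsilon^{-1}\int\mathcal J(\Gamma_\eta)(\rho+\eta)^{-1}dz$, where $\Gamma_\eta=k_\eta ff_*\mathbf 1_{\mathcal V^4}\,d\xi\,d\xi'$.

Let $\eta\to0$. A subsequence of these solutions converges weakly as measures, for every $z$. Whenever $\xi_\eta\to\xi$, the measures $k_\eta(\xi_\eta,\cdot)$ converge weakly to $K(\xi,\cdot)$. The latter gives no mass to $\partial(\mathcal V^2)$. Hence $\Gamma_\eta$ converges to the collision measure of the limit for the kernel $B_n$.

The equation and the boundary conditions pass to the limit. So does the entropy inequality, by lower semicontinuity. The kernel $B_n$ conserves momentum and energy, and the limiting problem is homogeneous of degree one. We may therefore normalize $\langle v_1^2,f^n\rangle=1$. This proves the claim.

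*Step 2: moment bounds.* From now on $n$ is large, and constants do not depend on $n$. The proof of (2.7) applies to $f^n$. In particular, the right-hand side of (2.5) is bounded.

Under the normalized measure $d\sigma$, the component $v_1'$ is uniformly distributed on an interval of length $|u|$. Thus

$$\big|\{\sigma:|v_1'|\le\delta\}\big|\le8\pi\delta/|u|, \tag{2.12}$$

and likewise for $v_*'$. Let $\mathcal A^n$ and $\mathcal A_{b_n}$ correspond to the kernels $B_n$ and $b_n$. By (2.1) and (2.12), we have on $\mathcal V^2$

$$|\mathcal A^n\psi-\zeta_n\mathcal A_{b_n}\psi|\le\frac Cn\zeta_n|u|^2\|\psi\|_S,\qquad|\mathcal A^n\psi-\zeta_n\mathcal A\psi|\le o(1)\,\zeta_n|u|^2\|\psi\|_S. \tag{2.13}$$

Put $\mathcal D_q^n=\langle\!\langle\zeta_n|u|^2S^{q-2}\rangle\!\rangle$. We have $\mathcal Av_1^2=\nu(|u|^2/3-u_1^2)$ and $\langle\!\langle u_1^2\rangle\!\rangle=1$. Testing with $v_1^2$ therefore gives $\int_0^1\mathcal D^n_2\le C$.

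Let $q\ge3$ and $L\ge2$. Distinguishing whether or not $|v|\le L|v_*|$, we get

$$v_{*1}^2|v|^{q-2}\le4L^{-2}|u|^2S^{q-2}+L^{q-2}v_{*1}^2|v_*|^{q-2}.$$

Test with $\psi_q$, and use (2.9), (2.13) and this inequality with $L$ large. For $n\ge n_0(q)$,

$$O_q+\int_0^1\mathcal D^n_q\le C+C\sup_zW_{q-2}.$$

Testing with $v_1|v|^{q-1}$ gives $\sup_zW_{q-1}\le O_q+C\int_0^1\mathcal D^n_q$. By Jensen's inequality, $W_{q-2}\le W_{q-1}^{(q-2)/(q-1)}$. Together these yield

$$O_q+\sup_zW_{q-1}+\int_0^1\mathcal D_q^n\,dz\le C_q\qquad(n\ge n_0(q)). \tag{2.14}$$

*Step 3: fast particles are present everywhere.* Let $\beta=\frac12\int b(1-\cos\theta)\,d\sigma$. Choose a convex $\Psi\in C^2(\mathbb R)$ with bounded second derivative, vanishing exactly on $(-\infty,1+\beta/\varepsilon]$. Put $\psi(z,v)=\Psi(v_1+\beta z/\varepsilon)$.

The azimuthal average of $v'-v$ is $-\frac12(1-\cos\theta)u$. By convexity,

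$$\zeta_n\mathcal A_{b_n}\psi\ge-\beta\,u_1\big(\partial_{v_1}\psi(v)-\partial_{v_1}\psi(v_*)\big),$$

where we also used that the right-hand side is nonpositive. Since $\langle v_1,f^n\rangle=0$, applying $\langle\!\langle\cdot\rangle\!\rangle$ to the right-hand side gives $-\beta\langle v_1\partial_{v_1}\psi,f^n\rangle$. This cancels the term coming from $\partial_z\psi$. By (2.13),

$$\varepsilon\frac d{dz}\langle v_1\psi,f^n\rangle\ge-\frac Cn\mathcal D^n_2.$$

At $z=0$ we have $\langle v_1\psi,f^n\rangle\ge c$, because $a_-\ge c$. Hence $\int_{v_1\ge1}v_1^3\,df_z^n\ge c$ for every $z$. By (2.14), there is $R_0$ such that

$$f_z^n\big(\{v_1\ge1,\ |v|\le R_0\}\big)\ge c\qquad\text{for all }z\in[0,1]. \tag{2.15}$$

*Step 4: absence of concentration.* Let $\vartheta_n=\zeta_n\min(1,|u|^2)$ and $\delta\le1/4$. Let $Z$ be either of the sets

$$Z_1=\{|u_1|\le\delta|u|\},\qquad Z_2=\{|v_1|\le\delta,\ |u|\ge1/2\}.$$

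By (2.12) and its analogue for $u_1'$, the set $\{\sigma:\xi'\in Z\}$ has measure at most $C\delta$ whenever $u\neq0$.

Let $\Gamma$ be the collision measure of $f^n_z$ for the kernel $\vartheta_n\min(b,1)\mathbf 1_{\mathcal V^4}\le B_n$. Then

$$\rho^{-1}\Gamma(\xi\in Z)\ge c\langle\!\langle\vartheta_n\mathbf 1_Z\rangle\!\rangle,\qquad\rho^{-1}\Gamma^*(\xi\in Z)\le C\delta\,\mathcal D^n_2.$$

For $L\ge2$ we have

$$\gamma\le L\gamma^*+\frac2{\log L}(\gamma-\gamma^*)\log\frac\gamma{\gamma^*}.$$

Taking $L=\delta^{-1/2}$ and using (2.5), we obtain

$$\int_0^1\langle\!\langle\vartheta_n\mathbf 1_Z\rangle\!\rangle\,dz\le\frac C{|\log\delta|}. \tag{2.16}$$

Outside $Z_1$ we have $\vartheta_n\le\delta^{-2}u_1^2$. So (2.16) shows that the functions $z\mapsto\langle\!\langle\vartheta_n\rangle\!\rangle$ are equi-integrable.

Next, take $Z=Z_2$ and restrict $v_*$ to the set in (2.15). The velocities $|v|>n/2$ are negligible, because $f^n_z(|v|>n/2)\le n^6(n/2)^{-7}W_7\to0$ and $\rho^n\ge c$. We conclude that

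$$\limsup_{n\to\infty}\int_0^1\frac{f_z^n(|v_1|\le\delta)}{\rho^n(z)}\,dz\le\frac C{|\log\delta|}. \tag{2.17}$$

*Step 5: passage to the limit.* For $\phi\in C_c^2$, the functions $z\mapsto\langle v_1^2\phi,f^n_z\rangle$ have uniformly bounded variation. By Helly's theorem and (2.14), along a subsequence $v_1^2f_z^n$ converges weakly to a probability measure $\pi_z$, for every $z$. Define $f_z=v_1^{-2}\mathbf 1_{v_1\ne0}\,\pi_z$, and let $\rho(z)\in(0,\infty]$ be its mass.

Choose a continuous function $\chi$, nondecreasing in $|t|$, with $\chi(t)=0$ for $|t|\le1/2$ and $\chi(t)=1$ for $|t|\ge1$. Then

$$\rho^n_\delta:=\langle\chi(v_1/\delta),f^n\rangle\to\rho_\delta:=\langle\chi(v_1/\delta),f\rangle,\qquad c\le\rho_\delta^n\le4\delta^{-2},$$

and $\rho_\delta\uparrow\rho$ as $\delta\downarrow0$. We also have $|1/\rho^n-1/\rho^n_\delta|\le C(1-\rho^n_\delta/\rho^n)$. So (2.17) gives $1/\rho^n\to1/\rho$ in $L^1$, and then

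$$\int_0^1(1-\rho_\delta/\rho)\,dz\le C/|\log\delta|.$$

Thus $\rho<\infty$ almost everywhere. Along a further subsequence, $\rho^n\to\rho$ almost everywhere. Therefore $f^n_z\to f_z$ weakly as finite measures, for almost every $z$. For these $z$, the fluxes $\langle v_1\psi,f^n_z\rangle$ converge for all test functions, since $\langle(v_1\psi)^2,f^n_z\rangle$ is bounded.

In the collision term, (2.13) allows us to replace $\mathcal A^n\psi$ by $\zeta_n\mathcal A\psi$. Cutting off the region $S\ge R$ continuously produces an error $O(1/R)$ in $L^1(dz)$, by (2.14). The remaining term converges for almost every $z$ and is bounded by $C_R\langle\!\langle\vartheta_n\rangle\!\rangle$. By Vitali's theorem it converges in $L^1(dz)$.

At the plates, the incoming and outgoing parts of $|v_1|f_\pm^n$ converge along a subsequence, together with all their moments. Hence (1.2), (2.3) and (2.4) hold in the limit.

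For almost every $z$, the collision measures converge vaguely on $\{\xi\ne\xi'\}$. Lower semicontinuity and Fatou's lemma give (2.5). Since $I_\pm<\infty$, the traces are functions. By (2.4), $f_z$ is not a Dirac mass, so it is a function by Lemma 2.5 (i).

Finally, $\sup W<\infty$, and $\int_0^1\mathcal D_q<\infty$ by Fatou's lemma. By (2.8), also $\int_0^1N_q<\infty$. Transforming back through (2.6) gives a weak solution. ∎

## 3 The hydrodynamic limit

In this section $\varepsilon\in(0,1]$, and $f$ is an arbitrary weak solution written in the mass variable.

The proof has three parts. First, two moments that play the roles of velocity and temperature satisfy exact equations. Together with the Povzner inequality, these show that the fluxes $\tau$ and $e$ are of order $\varepsilon$. Second, the entropy inequality forces the traces to be close to the wall Maxwellians, which identifies the fluxes and the fields. Third, a comparison principle in Fourier space gives local equilibrium.

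### 3.1 Moment equations and uniform bounds

Let $V=\langle v_1^2v_\parallel,f\rangle$, and recall that $W=\langle v_1^2|v|^2,f\rangle$. The following identities are classical, see [22, 23].

**Lemma 3.1.** *We have*

$$\varepsilon V'=-\nu\tau,\qquad\varepsilon W'=-\tfrac{4\nu}3e-\tfrac{2\nu}3U\cdot\tau. \tag{3.1}$$

*Proof.* By (2.2), $\mathcal A(v_1v_j)=-\nu u_1u_j$ for $j=2,3$, and

$$\mathcal A(v_1|v|^2)=-\nu u_1(|v|^2-|v_*|^2)+\tfrac\nu3|u|^2(v_1+v_{*1}).$$

Expanding the products and using (2.4) gives

$$\langle\!\langle u_1u_j\rangle\!\rangle=\tau_j,\qquad\langle\!\langle u_1(|v|^2-|v_*|^2)\rangle\!\rangle=2e,\qquad\langle\!\langle|u|^2(v_1+v_{*1})\rangle\!\rangle=2e-2U\cdot\tau.$$

Now apply (2.3). ∎

**Proposition 3.2.** *For every $q\ge3$,*

$$\sup_zW+O_q+\int_0^1(\mathcal D_q+N_q)\,dz\le C_q, \tag{3.2}$$

$$|\tau|+|e|\le C\varepsilon,\qquad\int_0^1\frac{D(f)}\rho\,dz\le C\varepsilon^2, \tag{3.3}$$

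$$\int|v_1|(1+|v|^q)\,|f_\pm-a_\pm M_\pm|\,dv\le C_q\sqrt\varepsilon. \tag{3.4}$$

*Proof.* Let $X=1+\sup W$. It is finite because $W$ is continuous on $[0,1]$.

*Step 1.* Integrate (2.3) over $[0,1]$ with $\psi=\psi_q$. Since $\langle v_1^2,f\rangle=1$, the error term in (2.9) contributes $CN_{q-2}$. The incoming fluxes are bounded by (2.7). Hence

$$\varepsilon O_q+\int_0^1\mathcal D_q\le C\varepsilon+C\int_0^1N_{q-2}.$$

Apply (2.8) with $K$ large, and absorb the finite quantity $\int\mathcal D_q$. This gives

$$\varepsilon O_q+\int_0^1\mathcal D_q\le C_qX^{(q-2)/2},\qquad\int_0^1N_q\le C_qX^{q/2}. \tag{3.5}$$

In particular, $\int_0^1|U|\le CX^{1/2}$.

*Step 2.* We have $|V(0)|+|V(1)|\le O_2\le C$. The first equation in (3.1) thus gives $|\tau|\le C\varepsilon$. By the second equation, $W$ differs from the affine interpolation of its end values by at most $CX^{1/2}$. Since $W(0)+W(1)\le O_3$, it follows that

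$$X\le C(1+O_3),\qquad|e|\le C\varepsilon X. \tag{3.6}$$

For $q>3$, Hölder's inequality and (3.5) give

$$O_3\le O_2^{\frac{q-3}{q-2}}O_q^{\frac1{q-2}}\le C_q\,\varepsilon^{-\frac1{q-2}}X^{1/2}.$$

Hence $X\le C_\delta\varepsilon^{-\delta}$ for every $\delta>0$. Inserting this in (3.5) gives $O_q\le C_q\varepsilon^{-2}$ for every $q$. Therefore

$$O_q\le O_0^{3/4}O_{4q}^{1/4}\le C_q\varepsilon^{-1/2}.$$

Moreover, (2.5) and (3.6) give $I_\pm\le C\varepsilon X\le C\varepsilon^{1/2}$.

*Step 3.* The inequality $t\log t-t+1\ge(\sqrt t-1)^2$ and (1.2) imply

$$\int|v_1|\big(\sqrt{f_\pm}-\sqrt{a_\pm M_\pm}\big)^2dv\le I_\pm.$$

By Cauchy–Schwarz,

$$\int|v_1|(1+|v|^q)\,|f_\pm-a_\pm M_\pm|\,dv\le C_qI_\pm^{1/2}(1+O_{2q})^{1/2}. \tag{3.7}$$

The right-hand side is bounded, by Step 2. So $O_q\le C_q$ for every $q$, and (3.6) gives $X\le C$.

Now (3.2) follows from (3.5). The bounds (3.3) and $I_\pm\le C\varepsilon$ follow from (3.6) and (2.5). A second use of (3.7) gives (3.4). ∎

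### 3.2 Convergence of the fluxes and of the fields

*Proof of Theorem 1.3 (ii).* Here $\|\cdot\|_p$ is the norm of $L^p(0,1)$ in the variable $z$.

*Step 1: closure relations.* Expanding the products and using (2.4), we obtain

$$\langle\!\langle Y_{11}\rangle\!\rangle=1-\rho T,\qquad2\langle\!\langle m_1Y_{1j}\rangle\!\rangle=V_j-U_j\quad(j=2,3), \tag{3.8}$$

$$6\sum_{j=1}^3\langle\!\langle m_1m_jY_{1j}\rangle\!\rangle=W-6T-2|U|^2+U\cdot V+\frac{1+|\tau|^2}\rho. \tag{3.9}$$

To check (3.9), note that

$$4\sum_jm_1m_jY_{1j}=(v_1^2-v_{*1}^2)(|v|^2-|v_*|^2)-\tfrac13|u|^2(v_1+v_{*1})^2.$$

Applied to the first product, $\langle\!\langle\cdot\rangle\!\rangle$ gives $W-N_2$. Applied to $|u|^2(v_1+v_{*1})^2$, it gives $W+N_2-2U\cdot V-2(1+|\tau|^2)/\rho$. Finally, $N_2=3T+|U|^2$.

By (2.11), the left-hand sides of (3.8) and (3.9) are bounded by $C(D(f)/\rho)^{1/2}(\mathcal D_4+\mathcal D_8)^{1/2}$. By Proposition 3.2, their $L^1$ norms are $O(\varepsilon)$. Since $1/\rho\le W\le C$, this gives

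$$\|1/\rho-T\|_1+\|U-V\|_1\le C\varepsilon. \tag{3.10}$$

The function $V$ is bounded, and $\|U\|_3\le C$ by (3.2). Thus

$$\|U-V\|_2^2\le\|U-V\|_1^{1/2}\|U-V\|_3^{3/2}\le C\sqrt\varepsilon.$$

With this, (3.9) yields

$$\big\|W-5T-|V|^2\big\|_1\le C\sqrt\varepsilon. \tag{3.11}$$

*Step 2: boundary values.* Let $p_\pm=\langle v_1^2,a_\pm M_\pm\rangle$. By (2.4) and (3.4), $p_\pm=1+O(\sqrt\varepsilon)$. For the Maxwellian $a_\pm M_\pm$, the moments $V$ and $W$ equal $p_\pm U_\pm$ and $p_\pm(5T_\pm+|U_\pm|^2)$. So, by (3.4), at the two plates

$$V=U_\pm+O(\sqrt\varepsilon),\qquad W=5T_\pm+|U_\pm|^2+O(\sqrt\varepsilon).$$

*Step 3: the profiles.* By (3.1), $V$ is affine. Hence

$$\|V-\tilde U\|_\infty+\big|\nu\tau/\varepsilon+\tilde U'\big|\le C\sqrt\varepsilon. \tag{3.12}$$

Insert (3.10) and (3.12) into the second equation of (3.1). We get

$$\Big\|\big(W-\tfrac13|\tilde U|^2\big)'+\frac{4\nu e}{3\varepsilon}\Big\|_1\le C\sqrt\varepsilon.$$

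The function $5\tilde T+\frac23|\tilde U|^2$ is affine. By Step 2, its end values agree with those of $W-\frac13|\tilde U|^2$ up to $O(\sqrt\varepsilon)$. Consequently,

$$\big\|W-5\tilde T-|\tilde U|^2\big\|_\infty+\Big|\frac{\nu e}\varepsilon+\big(\tfrac{15}4\tilde T+\tfrac12|\tilde U|^2\big)'\Big|\le C\sqrt\varepsilon. \tag{3.13}$$

Combining (3.10)–(3.13), we find

$$\|U-\tilde U\|_1+\|T-\tilde T\|_1+\|1/\rho-\tilde T\|_1\le C\sqrt\varepsilon. \tag{3.14}$$

*Step 4: return to the variable $x$.* By (2.6) and (3.14),

$$|P_F-\bar P|+\|x'-\bar x'\|_1+\|x-\bar x\|_\infty\le C\sqrt\varepsilon. \tag{3.15}$$

For the solution of (1.3) we have $\mu(\bar T)\partial_x=(\bar P/\nu)\partial_z$ and $\kappa=\frac{15}4\mu$. So (1.9) follows from (3.12), (3.13) and (3.15).

Since $\rho_F\,dx=dz$ and $\bar\rho(\bar x(z))\bar x'(z)=1$, we have

$$\int_0^1|\rho_F-\bar\rho|\,dx=\int_0^1\big|1-\bar\rho(x(z))\,x'(z)\big|\,dz\le C\sqrt\varepsilon.$$

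The other terms in (1.10) are bounded by (3.14), (3.15) and the smoothness of $\bar U$ and $\bar T$. ∎

### 3.3 Convergence of the distribution function

The following estimate is a stationary version of the comparison principle in [8, 25]. It rests on Bobylev's formula [6] and on the Lipschitz property of the gain term from [7].

**Proposition 3.3.** *There is $\varkappa\in(0,1)$ with the following property. Let $g$ be a probability density with mean $U$, temperature $T$ and finite fourth moment. Then, for every integer $j\ge1$,*

$$d_2(g,\mathcal M_{U,T})\le Cj\,\big(D(g)\,\langle|v|^4,g\rangle\big)^{1/2}+C\big(\varkappa^j\langle|v|^3,g\rangle\big)^{2/3}.$$

*Proof.* Put $\eta=(D(g)\langle|v|^4,g\rangle)^{1/2}$, $A=\langle|v|^3,g\rangle$ and $k_\pm=(k\pm|k|\sigma)/2$. Bobylev's formula reads

$$\widehat{Q^+(g,g)}(k)=\int b_\circ(k\cdot\sigma/|k|)\,\hat g(k_+)\hat g(k_-)\,d\sigma.$$

For $\psi=e^{-ik\cdot v}$, symmetrization gives

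$$\langle\psi,Q^+(g,g)-g\rangle=\frac14\iiint b_\circ[\psi](gg_*-g'g_*').$$

By (2.1) and (2.10), this is at most $C\eta|k|^2$ in absolute value.

Let $w=|\hat g-\widehat{\mathcal M}_{U,T}|$. Maxwellians are fixed points of $Q^+$, and characteristic functions are bounded by one. Therefore

$$w\le\mathscr Lw+C\eta|k|^2,\qquad\mathscr Lw(k):=\int b_\circ(k\cdot\sigma/|k|)\big(w(k_+)+w(k_-)\big)\,d\sigma. \tag{3.16}$$

The operator $\mathscr L$ preserves order. It satisfies $\mathscr L|k|^2=|k|^2$ and $\mathscr L|k|^3=\varkappa|k|^3$, where

$$\varkappa=\int b_\circ\big(\cos^3\tfrac\theta2+\sin^3\tfrac\theta2\big)\,d\sigma<1.$$

By (2.11) with $\Theta=1$, the covariance of $g$ differs from $TI$ by at most $C\eta$. Taylor's formula then gives $w\le C\eta|k|^2+CA|k|^3$. Iterating (3.16) $j$ times, we obtain

$$w\le Cj\eta|k|^2+CA\varkappa^j|k|^3.$$

Use this bound for $|k|\le(A\varkappa^j)^{-1/3}$, and the bound $w\le2$ for larger $|k|$. ∎

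*Proof of Theorem 1.3 (iii).* Let $g_z=f(z,\cdot)/\rho(z)$. Since $D(g_z)=D(f)/\rho^2$ and $1/\rho\le C$, estimate (3.3) gives $\int_0^1D(g_z)\,dz\le C\varepsilon^2$. Integrate Proposition 3.3 in $z$ and use (3.2):

$$\int_0^1d_2(g_z,\mathcal M_{U,T})\,dz\le Cj\varepsilon+C\varkappa^{2j/3}.$$

Taking $j$ to be a sufficiently large multiple of $\log(2/\varepsilon)$ proves (1.11).

Now let $\varepsilon\to0$ along any sequence. By (1.11) and (3.14), there is a subsequence along which, for almost every $z$, we have $D(g_z)\to0$ and $g_z\to\mathcal M_{\tilde U(z),\tilde T(z)}$ weakly. Lemma 2.5 (ii) and dominated convergence give

$$\int_0^1\big\|g_z-\mathcal M_{\tilde U(z),\tilde T(z)}\big\|_{L^1}\,dz\to0.$$

With (3.15) and (1.10), this shows that $F^\varepsilon\to\bar\rho\,\mathcal M_{\bar U,\bar T}$ in $L^1((0,1)\times\mathbb R^3)$. The limit does not depend on the subsequence. Finally, $\iint|v|^qF^\varepsilon=\int_0^1N_q\,dz\le C_q$ for every $q$, so the convergence holds with every polynomial weight. ∎

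## 4 Application to heat conduction and shear

The heat flux of a weak solution is

$$q_F(x)=\tfrac12\langle v_1|v-U_F|^2,F\rangle=e_F-U_F(x)\cdot\tau_F.$$

**Corollary 4.1.** *For $\varepsilon\in(0,1]$, every weak solution satisfies Fourier's law in the form*

$$\int_0^1\rho_F\,\Big|\frac{q_F}\varepsilon+\kappa(\bar T)\bar T'\Big|\,dx\le C\sqrt\varepsilon.$$

*In addition, the following holds.*

*(i) If both plates are at rest, then for every temperature ratio*

$$\bar T(x)=\sqrt{(1-x)T_-^2+xT_+^2},\qquad e_F=\frac{15}{8\nu}\big(T_-^2-T_+^2\big)\,\varepsilon+O(\varepsilon^{3/2}).$$

*(ii) If $T_-=T_+=T_0$ and $U_+-U_-=Ke_2$, then for every $K\in\mathbb R$*

$$P_F=T_0+\frac{K^2}{45}+O(\varepsilon^{1/2}),\qquad\tau_F=-\frac K\nu\Big(T_0+\frac{K^2}{45}\Big)\varepsilon\,e_2+O(\varepsilon^{3/2}).$$

*Proof.* The first estimate follows from (1.9) and (1.10). In case (i), $\bar U=0$, and (1.3) reduces to $(\bar T^2)''=0$. In case (ii), formula (1.6) gives $\bar P=T_0+K^2/45$ and $\mu(\bar T)\bar U'=\bar PKe_2/\nu$. In both cases we conclude by (1.9). ∎
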